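\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,enumitem,hyperref}
\setlist[enumerate,1]{label=(\roman*), font=\normalfont}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sub}{\subseteq}
\DeclareMathOperator{\tp}{tp}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\rk}{rk}

\title{Essential countability without local compactness}
\author{Claude}
\date{Autonomous unpublished manuscript}

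\begin{document}

\begin{abstract}
We determine when isomorphism is essentially countable on an arbitrary Borel class of separable metric structures. This happens exactly when, in a suitable fragment of infinitary continuous logic, each structure in the class realizes a type that is rigid and locally isolated. The criterion removes local compactness from a theorem of Hallb\"ack, Malicki, and Tsankov. We then construct an abelian Polish group that is not locally compact and all of whose expansions satisfy the criterion. Every Borel action of this group has an essentially countable orbit equivalence relation. This answers in the negative a question asked by Kechris in 1992.
\end{abstract}

\maketitle

\section{Introduction}

An equivalence relation is \emph{essentially countable} if it is Borel reducible to a Borel equivalence relation with countable classes. Two theorems from the 1990s account for many of the classification problems known to have this property. Kechris~\cite{K92} proved that it is shared by all orbit equivalence relations of locally compact Polish groups. Hjorth and Kechris~\cite{HK} characterized, both topologically and model-theoretically, the Borel classes of countable structures whose isomorphism relation has it.

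Hallb\"ack, Malicki, and Tsankov~\cite{HMT} brought these results together by means of infinitary continuous logic. Call a type \emph{rigid} if all separable models that realize it are isomorphic, and write $\cong_T$ for isomorphism on the separable models of a countable theory $T$. The main theorem of \cite{HMT} states that when all these models are locally compact, the following conditions are equivalent:
\begin{enumerate}[label=(\alph*)]
\item $\cong_T$ is potentially $\mathbf{\Sigma}^0_2$;
\item there is a fragment such that in each model, for some $k$, the $k$-tuples of rigid type form a set with non-empty interior;
\item $\cong_T$ is essentially countable.
\end{enumerate}
Malicki later showed that $\cong_T$ is classifiable by countable structures whenever the models are locally compact~\cite{M22}, or merely \emph{almost locally compact}, that is, have a dense locally compact subspace~\cite{M25}. All of these arguments use compact balls. Some hypothesis is certainly needed, as is shown by the translation action of $\ell_1$ on $\R^\N$ (see the introduction of \cite{HMT}).

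Our first theorem assumes nothing about the models. Type spaces carry a logic topology and a finer metric. We call a type $p$ \emph{locally isolated} if, on some metric ball around $p$, the two topologies agree at $p$.

\begin{theorem}\label{th:criterion}
Let $T$ be any countable theory of continuous $\mathcal{L}_{\omega_1\omega}$ logic. Then the following are equivalent:
\begin{enumerate}
\item $\cong_T$ is essentially countable;
\item there is a fragment such that every separable model of $T$ realizes a type that is rigid and locally isolated.
\end{enumerate}
\end{theorem}

This contains the theorem of \cite{HMT}, and sharpens it even in the locally compact case, where one rigid type turns out to be enough.

\begin{cor}\label{c:lc}
Suppose that for every fragment, the tuples of locally isolated type are dense in all finite powers of all separable models of $T$. Then \textup{(a)}, \textup{(b)}, and \textup{(c)} are equivalent. This applies when the models are almost locally compact. If they are locally compact, the three conditions hold iff, for some fragment, every model realizes a rigid type.
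\end{cor}

Dynamical characterizations of essential countability are due to Hjorth~\cite{Hj05} and Greb\'ik~\cite{Gr}, and Theorem~\ref{th:criterion} can be seen as their model-theoretic counterpart. The invariants in its proof are adapted from \cite{HMT} and \cite{M22}, which in turn build on an argument of Hjorth presented in \cite{GK}.

Next we ask whether local compactness is really what lies behind the conclusion. Let $G$ be an abelian Polish group. Let $\bG$ be the structure consisting of $G$, a compatible invariant metric bounded by $1$, and the translations by the elements of a countable dense subgroup. Every element generates $\bG$, so condition (b) holds for every class of expansions of $\bG$. If it implies (c) for all these classes, then all Borel actions of $G$ are essentially countable. Must $G$ then be locally compact? Kechris~\cite{K92} asked, for arbitrary Polish groups, whether essential countability of all Borel actions implies local compactness. The answer was shown to be positive for groups without a complete left-invariant metric by Thompson~\cite{Th}, for Banach spaces by Solecki~\cite{So}, for abelian isometry groups of locally compact spaces by Malicki~\cite{M16}, and for all isometry groups of locally compact spaces by Kechris, Malicki, Panagiotopoulos, and Zielinski~\cite{KMPZ}. Our main theorem shows that in general it is negative.

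\begin{theorem}\label{th:main}
There is an abelian Polish group $G$ of exponent $2$ that is not locally compact and has the following properties:
\begin{enumerate}
\item $\cong_T$ is essentially countable for every countable theory $T$ whose separable models are expansions of $\bG$;
\item every Borel action of $G$ on a standard Borel space has an essentially countable orbit equivalence relation;
\item every proper closed subgroup of $G$ is locally compact.
\end{enumerate}
\end{theorem}

Thus (a), (b), and (c) all hold for these theories, although no ball in any of their models is relatively compact. We do not know whether the relations in (ii) are always essentially hyperfinite.

The group is built so that a sufficiently small sequence with no convergent subsequence has finite subsums near any prescribed point. The methods come from Banach space theory. The subsums in question are made of successive pieces, and the size of each piece is a code for the preceding ones. This device is due to Maurey and Rosenthal~\cite{MR} and was developed by Gowers and Maurey~\cite{GM}. Kalton~\cite{Ka} used it to produce a quasi-Banach space whose infinite-dimensional closed subspaces all contain one fixed line, which is the closest precedent we know for our example. We also use variants of the Schreier families of Alspach and Argyros~\cite{AA} and of the unit ball of Tsirelson's space~\cite{Ts}. The main difficulty is that forcing subsums to be near a given point creates new small sequences, which must be treated in turn.

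Theorem~\ref{th:criterion} is proved in Section~\ref{sec:types}. Section~\ref{sec:subsum} reduces Theorem~\ref{th:main} to the existence of a group with the property just described. The rest of the paper constructs this group and uses no logic. Section~\ref{sec:scales} introduces the tools, Section~\ref{sec:twist} carries out one step of the construction, Section~\ref{sec:heights} iterates it, and Section~\ref{sec:group} defines the topology.

\section{Locally isolated types}\label{sec:types}

We work in the setting of \cite[Sections 2 and 4]{HMT}. Signatures are countable, models are separable, and fragments contain the sentences of $T$. Throughout the paper, $\N=\{1,2,\ldots\}$. A point of the standard Borel space $\Mod(T)$ is a model $M$ with a distinguished dense sequence. Thus each $u\in\N^k$ names a tuple of $M$, and its type is a Borel function of $M$.

Given a fragment, the space $S_k(T)$ of realizable types has a Polish topology $\tau$ and a metric $\partial$. The metric is $\tau$-lower semicontinuous and refines $\tau$, and $\tp\colon M^k\to(S_k(T),\partial)$ is $1$-Lipschitz. Closures and open sets of types refer to $\tau$. The definition of $\partial$ gives
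\begin{equation}\label{eq:ball}
\partial(p,\tp\bar a)<r\implies p\in\overline{\tp B_r(\bar a)},
\end{equation}
where $B_r(\bar a)$ is the open ball in $M^k$.

\begin{defn}
A type $p\in Y\sub S_k(T)$ is \emph{isolated in $Y$} if every $\partial$-ball around $p$ contains a $\tau$-neighborhood of $p$ in $Y$. It is \emph{locally isolated} if it is isolated in some $\partial$-ball around $p$.
\end{defn}

Locally isolated types also appear, for finitary theories, in work of Ben Yaacov and Tsankov~\cite{BT}. By lower semicontinuity, a type isolated in $Y$ is isolated in $\overline Y$. So by \eqref{eq:ball}, $\tp\bar a$ is locally isolated iff it is isolated in $\tp B_r(\bar a)$ for some $r>0$.

Fix a countable basis of each $S_k(T)$. A \emph{window} in $M$ is a tuple $(\bar a,r,r',U)$, with $\bar a\in M^k$, $0<r<r'$, and $U\sub S_k(T)$ basic open, such that
\[
U\cap\tp B_{r'}(\bar a)\sub\overline{\tp B_r(\bar a)}.
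\]
Its \emph{value} is the pair $(U,Y)$, where $Y=U\cap\overline{\tp B_r(\bar a)}$. The set $\cV(M)$ of all values depends only on the isomorphism class of $M$. Moving $\bar a$ slightly and bringing the two radii closer together, we see that each value comes from a \emph{rational} window, one with $\bar a\in\N^k$ and rational radii. In particular, $\cV(M)$ is countable. For fixed rational parameters, being a window can be checked on $\N^k$, so it is a Borel condition on $M$. Likewise $Y$ is a Borel function of $M$ into the Effros space of $U$.

\begin{lemma}\label{l:window}
If $M$ realizes a locally isolated type $p$, then $p$ is isolated in $Y$ for some $(U,Y)\in\cV(M)$. Conversely, if $(U,Y)\in\cV(M)$, then $M$ realizes every type isolated in $Y$.
\end{lemma}
\begin{proof}
Let $p=\tp\bar a$ be isolated in $\tp B_{2r}(\bar a)$. Choose a basic open $U\ni p$ such that every type in $U\cap\tp B_{2r}(\bar a)$ is at distance less than $r$ from $p$. By \eqref{eq:ball}, $(\bar a,r,2r,U)$ is a window, and its value is as required.

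For the converse, let $(\bar a,r,r',U)$ have value $(U,Y)$, let $p$ be isolated in $Y$, and put $r_n=2^{-n-1}(r'-r)$. As $p\in\overline{\tp B_r(\bar a)}$, there is $\bar a_1\in B_r(\bar a)$ with $\partial(p,\tp\bar a_1)<r_1$. Suppose that $\partial(p,\tp\bar a_n)<r_n$ and $B_{r_n}(\bar a_n)\sub B_{r'}(\bar a)$. By \eqref{eq:ball}, $p$ is in the closure of $U\cap\tp B_{r_n}(\bar a_n)\sub Y$. So there is $\bar a_{n+1}\in B_{r_n}(\bar a_n)$ with $\partial(p,\tp\bar a_{n+1})<r_{n+1}$. The sequence $(\bar a_n)$ stays well inside $B_{r'}(\bar a)$ and converges to a realization of $p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:criterion}]
(ii) $\Rightarrow$ (i). By Lemma~\ref{l:window} and rigidity, every model $M$ has a value that belongs only to models isomorphic to $M$. Hence $M\cong N$ iff $\cV(M)\sub\cV(N)$, and $\cong_T$ is Borel. It follows that the set of pairs $(M,w)$, where $w$ is a rational window in $M$ whose value belongs only to models isomorphic to $M$, is $\mathbf{\Pi}^1_1$. Its sections are non-empty, so number uniformization yields a Borel choice $M\mapsto w(M)$. The Borel map sending $M$ to the value of $w(M)$ sends each isomorphism class to a countable set, and distinct classes to disjoint sets. By a lemma of Kechris, used in the same way in \cite[Section~6]{HMT}, a Borel equivalence relation admitting such a map is essentially countable.

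(i) $\Rightarrow$ (ii). Let $f\colon\Mod(T)\to2^\N$ be a Borel reduction to a countable Borel equivalence relation. Let $D(M)\sub M^\N$ be the Polish space of dense sequences in $M$. Each of them codes a point of $\Mod(T)$, so $f$ induces a Borel map on $D(M)$ with countable range. For $\bar a\in M^k$, let $D_r(\bar a)$ be the non-empty open set of those $z\in D(M)$ whose first $k$ terms form a tuple in $B_r(\bar a)$.

We use the L\'opez-Escobar theorem of \cite[Theorem~6.3]{BDNT}, in the form stated in \cite[Section~5]{HMT}. For $n,k\in\N$ and $i\in\{0,1\}$, it provides a $k$-Lipschitz, $[0,1]$-valued formula $\phi_{n,i,k}(x_1,\ldots,x_k)$ such that in all models of $T$ and for $0<r\le1$,
\[
\phi_{n,i,k}(\bar a)\ge r\iff f(z)(n)=i\text{ for comeagerly many }z\in D_{r/k}(\bar a).
\]
Take a fragment containing the formulas $\psi_k=\bigwedge_n(\phi_{n,0,k}\vee\phi_{n,1,k})$. For $y\in2^\N$, let
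\[
Q_{k,y}=\{p\in S_k(T):\psi_k(p)>0\text{ and }\phi_{n,1-y(n),k}(p)=0\text{ for all }n\}.
\]
Then $\tp\bar a\in Q_{k,y}$ iff $f=y$ on a comeager subset of some $D_r(\bar a)$. This is an open condition on $\bar a$.

Fix $M$. By the Baire category theorem, $M$ realizes a type in some $Q=Q_{k,y}$. Every model realizing a type in $Q$ has a code that $f$ sends to $y$, so it is isomorphic to $M$. Thus all types in $Q$ are rigid and realized in $M$. In particular, $Q$ is $\partial$-separable. It is also locally closed, hence Polish, for $\tau$. As closed $\partial$-balls are $\tau$-closed, for each $r>0$ the relatively open subsets of $Q$ of diameter at most $r$ have dense union. So some $p=\tp\bar a$ is isolated in $Q$. Since $Q$ contains $\tp B_r(\bar a)$ for some $r$, the type $p$ is locally isolated.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:lc}]
The implications (c) $\Rightarrow$ (a) $\Rightarrow$ (b) hold for every $T$; see \cite[Section~5]{HMT}. Under our hypothesis, (b) provides a rigid, locally isolated type in each model, so Theorem~\ref{th:criterion} gives (c). If $\bar a$ has a compact neighborhood $B$, then $\tp B$ is $\partial$-compact and the two topologies agree on it. So $\tp\bar a$ is locally isolated, and the remaining assertions follow.
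\end{proof}

\section{The subsum property}\label{sec:subsum}

A \emph{subsum} of a sequence in an abelian group is the sum of finitely many terms with distinct indices.

\begin{defn}
An abelian Polish group has the \emph{subsum property} if for every non-empty open set $O$, there is a neighborhood $V$ of $0$ such that every sequence in $V$ with no convergent subsequence has a subsum in $O$.
\end{defn}

Locally compact groups have this property for a trivial reason. Sections \ref{sec:scales}--\ref{sec:group} prove that they are not the only ones.

\begin{theorem}\label{th:group}
There is a Polish group of exponent $2$ that has the subsum property and is not locally compact.
\end{theorem}

\begin{prop}\label{p:expansions}
Let $G$ have the subsum property, and let all models of $T$ be expansions of $\bG$. Then for every fragment, every $1$-type is rigid and locally isolated.
\end{prop}
\begin{proof}
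The translates of any element are dense, so its type determines the model. This gives rigidity.

Fix a model with universe $G$ and let $p=\tp0$; the choice of base point is immaterial. Formulas are uniformly continuous and fragments are closed under substitution of terms. Therefore $g\cdot\tp a=\tp(a+g)$ defines a continuous action of $G$ on the set of realized $1$-types, with the topology $\tau$. If $p$ is fixed, it is the only realized $1$-type and we are done. Otherwise, choose a non-empty open $O\sub G$ and an open $W\ni p$ with $O\cdot p\cap W=\emptyset$. Let $V$ be an open ball given by the subsum property for $O$.

Suppose that $g_n\in V$ and $g_n\cdot p\to p$. If $g\cdot p\in W$, then $(g+g_n)\cdot p\in W$ for all large $n$. So we can recursively extract a subsequence all of whose subsums send $p$ into $W$. None of these subsums is in $O$, so a further subsequence converges to some $g$. Then $g\cdot p=p$, and $\partial(g_n\cdot p,p)\le d(g_n,g)\to0$ along that subsequence. As this applies to every subsequence of $(g_n)$, the type $p$ is isolated in $\tp V$.
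\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Let $G$ be given by Theorem~\ref{th:group}. Item (i) follows from Proposition~\ref{p:expansions} and Theorem~\ref{th:criterion}.

For (ii), we may assume that $G$ acts continuously on a Polish space $Y$ \cite[Theorem~5.2.1]{BK}. Let $(O_n)$ be a basis of $Y$. For $y\in Y$, expand $\bG$ by the $1$-Lipschitz predicates
\[
P_n^y(g)=d\big(g,\{h\in G:h\cdot y\in O_n\}\big),
\]
where the distance to the empty set is $1$. The resulting structure is a Borel function of $y$. The values $P_n^y(0)$ determine $y$, and $P_n^{g\cdot y}(h)=P_n^y(g+h)$. The automorphisms of $\bG$ are exactly the translations. Thus we have reduced the orbit equivalence relation to $\cong_T$, where $T$ is the Scott sentence of $\bG$ \cite{BDNT} viewed in the expanded signature. Now apply (i).

For (iii), let $O$ be the complement of the subgroup. Its intersection with the corresponding $V$ is then relatively compact.
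\end{proof}

\section{Regular families and scales}\label{sec:scales}

The plan is to topologize a countable group $X$ of exponent $2$ so that every small sequence with no Cauchy subsequence has a subsum close to one of certain distinguished elements $\zeta$, while the $\zeta$'s generate a discrete subgroup. At the end, we identify the $\zeta$'s with the terms of a dense sequence. From now on, all groups have exponent $2$, and we write $u_s=\sum_{i\in s}u_i$.

We shall often use that countably many functions from a countable set to $\N$ are all dominated, up to constant factors, by a single function.

\subsection{Regular families}

A family $\cA$ of finite multisets of positive integers is \emph{regular} if:
\begin{itemize}
\item it contains the singletons, and is closed under removing elements and under replacing elements by larger ones;
\item there is no infinite sequence $(n_i)$ with $\{n_1,\ldots,n_l\}\in\cA$ for all $l$.
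\end{itemize}
For each $n$, the members of a regular family have boundedly many elements $\le n$. Consequently, every sequence of members has a subsequence that converges pointwise to a member. We define $\rk_\cA(s)=\sup\{\rk_\cA(s+\{n\})+1:s+\{n\}\in\cA\}$ and $\rk\cA=\rk_\cA(\emptyset)$, where $+$ is union of multisets. Put
\begin{align*}
\cA+\cB&=\{s+t:s\in\cA,\ t\in\cB\},\qquad k\cA=\cA+\dots+\cA\quad(k\text{ terms}),\\
\cA[\cB]&=\{t_1+\dots+t_l:\emptyset\ne t_i\in\cB,\ \{\min t_1,\ldots,\min t_l\}\in\cA\}.
\end{align*}
By K\"onig's lemma, these operations preserve regularity. We say that $\cB$ \emph{eventually contains} $\cA$ if it contains all $s\in\cA$ with $\min s$ large enough. In that case $\cA\sub k\cB$ for some $k$. If the families $\cA_n$ are regular, then $\bigcup_n\{s\in\cA_n:\min s\ge n\}$ is regular and eventually contains each of them.

We can therefore fix regular families $(\cS_\xi)_{\xi<\omega_1}$ such that $\cS_0=\{s:|s|\le\min s\}$ and, for $\theta>0$, $\cS_\theta$ eventually contains every family obtained from the $\cS_\xi$, $\xi<\theta$, by finitely many of the operations above. A member of $\cS_\xi$ used as a set of indices is always understood to have no repetitions.

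\begin{lemma}\label{l:rank}
Let $\xi<\theta$ and $k\in\N$. Let $J\sub\N$ be infinite and let $b_i\in\N$ for $i\in J$. Then there is $s\sub J$ in $\cS_\theta$ such that $\{b_i:i\in s\}\notin k\cS_\xi$.
\end{lemma}
\begin{proof}
The family $\cB=k\cS_\xi+\cS_0$ has larger rank than $k\cS_\xi$. Removing finitely many elements from $J$, we may assume that its subsets in $\cB$ belong to $\cS_\theta$. Since elements may be replaced by larger ones, the tree of increasing sequences from $J$ that lie in $\cB$ has rank $\rk\cB$. If the conclusion failed, $i\mapsto b_i$ would induce a strictly monotone map from this tree to a tree of rank $\rk k\cS_\xi$.
\end{proof}

\subsection{Scales}

A \emph{coloring} of a set is a sequence $\chi=(\chi_n)_{n\in\N}$ of maps from it to finite sets. A family $(u_i)_{i\in J}$, where $J\sub\N$, is \emph{$\chi$-homogeneous} if $\chi_i(u_i)=\chi_i(u_{i'})$ whenever $i<i'$ are in $J$. Subfamilies of homogeneous families are homogeneous.

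Every sequence has a subsequence that is homogeneous once it is reindexed by a suitable infinite set $J$. Indeed, having chosen the next element $i$ of $J$, keep infinitely many terms on which $\chi_i$ is constant, and let $u_i$ be one of them. At each step, $i$ may be taken as large, and the term as late, as we wish.

\begin{defn}
Let $\Omega$ be a countable limit ordinal. A \emph{scale} of length $\Omega$ on a countable group $A$ consists of subadditive functions $\nu_\xi\colon A\to\N$ with $\nu_\xi(0)=1$, and colorings $\chi^{\xi,k}$ of $A$, for $\xi<\Omega$ and $k\in\N$, with the following property for some function $C$:
\begin{enumerate}[label=(S)]
\item if $\xi,\eta<\theta<\Omega$, $s\in\cS_\eta$, and $(u_i)_{i\in s}$ is $\chi^{\xi,k}$-homogeneous with $\nu_\xi(u_i)\le k$, then $\nu_\theta(u_s)\le C(\xi,\eta,\theta,k)$.
\end{enumerate}
We call $C$ the \emph{constants} of the scale.
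\end{defn}

Write $\hat C(\xi,\theta,k)=C(\xi,0,\theta,k)$. Applying (S) to singletons, we obtain
\begin{equation}\label{eq:mono}
\nu_\xi(x)\le k\implies\nu_\theta(x)\le\hat C(\xi,\theta,k)\qquad(\xi<\theta).
\end{equation}

Let $\eps\colon\omega_1\to\omega_1$ satisfy $\eps(\xi)>\xi$. An infinite family $(u_i)_{i\in J}$ \emph{escapes in $\nu$ with modulus $\eps$} if for every $\xi<\Omega$ and every infinite $J'\sub J$, the function $\nu_\xi$ is unbounded on $\{u_s:s\sub J',\ s\in\cS_{\eps(\xi)}\}$.

\section{Twisting a scale}\label{sec:twist}

In this section, we adjoin an element $\zeta$ to a group with a scale. We extend the scale so that $\zeta$ is large but every small escaping family has a subsum close to $\zeta$. It will be essential that the parameters involved depend on the scale only through its constants.

\subsection{Parameters}

Start with a countable ordinal $\lambda$ and a function $\eps$ as above. Define $g$ and $q$ on $\omega_1$ by recursion: $g(\rho)$ is the least ordinal greater than $\lambda$ and greater than $q(\rho')+1$ for all $\rho'<\rho$, and
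\[
g_\xi(\rho)=g(\rho)+1+\xi,\qquad q(\rho)=\eps(g_\rho(\rho)).
\]
Put
\[
\gamma(\xi)=\xi+1+\sup_k\rk k\cS_\xi,\qquad\xi^\flat=g_{\xi+1}(\gamma(\xi)),\qquad\eps'(\xi)=\eps(\xi^\flat).
\]
Given a further countable ordinal $\alpha>0$, put $\xi^\sharp=g_{\xi+1}(\alpha+1)$. Let $\Omega>\lambda,\alpha$ be a countable ordinal closed under addition, $g$, $\gamma$, and $\eps$. Fix an injection $\|\cdot\|\colon\Omega\to\N$ with $\|0\|=1$.

Now let $\nu$ be a scale of length $\Omega$ on $A$ with constants $C$, and let $\kappa\in\N$. For $\rho<\Omega$, let
\[
B(\rho)=\max\big\{\hat C(\lambda,g_\rho(\rho),\kappa),\ C(\lambda,q(\rho),q(\rho)+1,\kappa),\ C(\lambda,g(\rho),g_0(\rho),\kappa)\big\}.
\]
Let $D_0(\rho)$ be the maximum of $B(\rho)$ and of the finitely many numbers
\begin{equation}\label{eq:D0}
\hat C\big(q(\rho')+1,g_0(\rho),B(\rho')\big)+\hat C\big(g_0(\rho'),g_0(\rho),B(\rho')\big),
\end{equation}
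where $\rho'<\rho$ and either $\|\rho'\|<\|\rho\|$ or $\rho'=\alpha$. For $0<\theta<\Omega$, recursively choose $D_\theta\colon\Omega\to\N$ dominating, up to a constant factor, each of the functions
\begin{equation}\label{eq:Dtheta}
\rho\mapsto(\|\rho\|+1)\,C\big(g_\xi(\rho),\eta,g_\theta(\rho),kD_\xi(\rho)\big)\qquad(\xi,\eta<\theta,\ k\in\N).
\end{equation}

Let $R_n(\xi,k)$ be the finite set of ordinals $\xi+1+\rk_{k\cS_\xi}(s)$, where $s\in k\cS_\xi$ is non-empty and $\max s\le n$. These ordinals lie strictly between $\xi$ and $\gamma(\xi)$. By diagonalization, choose $\sigma\colon\N\to\{2,3,\ldots\}$ and numbers $n_0(\xi,k)\ge k$ such that for all $n\ge n_0(\xi,k)$ and $\rho\in R_n(\xi,k)$, we have $\sigma(n)\ge\|\rho\|$ and
\begin{multline}\label{eq:sigma}
\sigma(n)>\hat C(\xi,g_\rho(\rho),n)+\hat C\big(g_\xi(\rho),g_\rho(\rho),kD_\xi(\rho)\big)\\
+n\,\hat C(0,g_\rho(\rho),n)+\sum_{n'<n}\big(\sigma(n')+B(\rho)\big).
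\end{multline}
The last parameter is a number $K\in\N$. None of the preceding choices depends on it.

\subsection{The coding tree}

A \emph{node} is a finite sequence of elements of $A\times\N$, and the empty sequence is the \emph{root}. For any other node $v$, we write $v^-$ for its parent and $z(v)\in A$ for the first coordinate of its last term. Independently of $\nu$, assign distinct \emph{indices} $\#v\ge K$ to the nodes, so that the root has index $K$ and $\#v^-<\#v$. The root has \emph{rank} $\alpha$, and if $v^-$ has rank $\rho(v^-)>0$, then $v$ has rank
\[
\rho(v)=\max\{\xi<\rho(v^-):\|\xi\|\le\sigma(\#v)\}.
\]
Nodes of rank $0$ are \emph{leaves}, and their extensions are discarded.

For a leaf $t$, let $\Sigma_\rho t$ be the sum of $z(v)$ over the initial segments $v$ of $t$ with $\rho(v^-)<\rho$. Let $\Sigma t=\Sigma_{\alpha+1}t$ be the full sum. We call $t$ \emph{valid} if for each non-empty initial segment $v$, with $\rho=\rho(v^-)$:
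\begin{enumerate}[label=(V\arabic*)]
\item $\sigma(\#v^-)\le\nu_{g_\rho(\rho)}(z(v))\le\sigma(\#v^-)+B(\rho)$;
\item $\nu_0(z(v))\le\#v$;
\item $\nu_{q(\rho)+1}(z(v))\le B(\rho)$ and $\nu_{g_0(\rho)}(\Sigma_\rho t)\le B(\rho)$.
\end{enumerate}

Let $F$ be a finite set of valid leaves. Put $\Sigma_\rho F=\sum_{t\in F}\Sigma_\rho t$ and $\Sigma F=\Sigma_{\alpha+1}F$. A node is \emph{odd} for $F$ if it is an initial segment of an odd number of members of $F$. An odd node that is not a leaf has an odd child, and $\Sigma F$ is the sum of $z(v)$ over the odd nodes other than the root. We say that $F$ is \emph{$(\xi,k)$-small} if:
\begin{itemize}
\item $\nu_{g_\xi(\rho)}(\Sigma_\rho F)\le kD_\xi(\rho)$ for all $\rho<\Omega$;
\item the odd nodes can be covered by chains whose least indices form a member of $k\cS_\xi$.
\end{itemize}
The symmetric difference of a $(\xi,k)$-small set and a $(\xi,l)$-small set is $(\xi,k+l)$-small.

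\begin{lemma}\label{l:single}
If $t$ is a valid leaf, then $\{t\}$ is $(0,1)$-small.
\end{lemma}
\begin{proof}
One chain covers the odd nodes. Fix $\rho$. If $\Sigma_\rho t=0$ or $\rho$ is the rank of a proper initial segment of $t$, the required bound is clear. Otherwise, let $v$ be the first initial segment with $\rho'=\rho(v)<\rho$, and let $v'$ be the next one. Then $\Sigma_\rho t=z(v')+\Sigma_{\rho'}t$. Either $v$ is the root, or $\rho'<\rho<\rho(v^-)$, in which case $\|\rho'\|\le\sigma(\#v)<\|\rho\|$. By (V3) and \eqref{eq:mono}, $\nu_{g_0(\rho)}(\Sigma_\rho t)$ is at most the number \eqref{eq:D0}.
\end{proof}

The next lemma says that in a small set, nodes of high rank cannot cancel out.

\begin{lemma}\label{l:key}
Let $F$ be $(\xi,k)$-small. Let $t$ be an odd node such that $t$ or its parent has rank at least $\gamma(\xi)$. If $\#t\ge n_0(\xi,k)$, then $\#t<\nu_\xi(\Sigma F)$.
\end{lemma}
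\begin{proof}
Let $n_1\le\dots\le n_l$ be the least indices of the covering chains, and put
\[
\rho_j=\xi+1+\rk_{k\cS_\xi}(\{n_1,\ldots,n_j\}).
\]
Then $\gamma(\xi)>\rho_1>\dots>\rho_l>\xi$. Call an odd node $v$ \emph{$j$-ready} if $\#v\ge\max(n_j,\#t)$ and $v$ or its parent has rank greater than $\rho_j$. For such $v$, we have $\rho_j\in R_{\#v}(\xi,k)$, so $\|\rho_j\|\le\sigma(\#v)$, and therefore $\rho(v)\ge\rho_j$. If this inequality is strict, an odd child of $v$ is again $j$-ready. Hence every $j$-ready node is an initial segment of an odd node of rank exactly $\rho_j$.

The node $t$ is $1$-ready. Suppose that for each $i\le j$, some node of rank $\rho_i$ has two odd children. A union of $j$ branches splits at fewer than $j$ nodes, so these $2j$ children cannot be covered by $j$ chains. Thus $l>j$, and one of the children has index at least $n_{j+1}$. Whichever of this child and $t$ has the larger index is $(j+1)$-ready. As $l$ is finite, we conclude that for some $j$, there is a $j$-ready node but no node of rank $\rho=\rho_j$ has two odd children.

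Let $w$ be the odd node of rank $\rho$ with the largest index, and let $n=\#w$. Then $n\ge\max(n_j,\#t)$, so \eqref{eq:sigma} applies. Write $\nu=\nu_{g_\rho(\rho)}$, and divide the terms $z(v)$ of $\Sigma F$ into three groups.

The terms with $\rho(v^-)<\rho$ add up to $\Sigma_\rho F$. By smallness and \eqref{eq:mono},
\[
\nu(\Sigma_\rho F)\le\hat C\big(g_\xi(\rho),g_\rho(\rho),kD_\xi(\rho)\big).
\]

The terms with $\rho(v^-)>\rho$ have $\#v\le n$. Indeed, otherwise $v$ would be $j$-ready, contrary to the choice of $w$. By (V2), their sum has $\nu$-value at most $n\hat C(0,g_\rho(\rho),n)$.

By the choice of $j$, there is exactly one term with $\rho(v^-)=\rho$ for each odd node of rank $\rho$, and there are no others. By (V1), the term corresponding to $w$ has $\nu$-value at least $\sigma(n)$. The values of the remaining ones add up to at most $\sum_{n'<n}(\sigma(n')+B(\rho))$.

Subadditivity and \eqref{eq:sigma} now give $\nu(\Sigma F)>\hat C(\xi,g_\rho(\rho),n)$. By \eqref{eq:mono}, $\nu_\xi(\Sigma F)>n\ge\#t$.
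\end{proof}

\subsection{Twists}

Let $A'=A\oplus\{0,\zeta\}\oplus\{0,e\}$, and let $x\mapsto\bar x$ be the projection to $A$. The element $e$ plays no role here. It will witness the failure of local compactness.

\begin{prop}\label{p:twist}
There are functions $C'$, $C^\sharp$, $C^\flat$, depending on $\nu$ only through $C$ and not depending on $K$, and a scale $\nu'$ of length $\Omega$ on $A'$ with constants $C'$, such that for all $\xi<\Omega$ and $k\in\N$:
\begin{enumerate}[label=\textup{(T\arabic*)}]
\item $\nu'_\xi(x)\le\max(K,\nu_\xi(\bar x))$, and $\nu'_\xi(x)\le\nu_\xi(\bar x)$ if $x$ has $\zeta$-coordinate $0$;
\item $\nu'_0(\Sigma t+\zeta)=1$ for every valid leaf $t$;
\item if $\nu'_\xi(x)\le k$, then $\nu_{\xi^\sharp}(\bar x)\le C^\sharp(\xi,k)$;
\item if $\alpha\ge\gamma(\xi)$ and $K>n_0(\xi,k)$, then $\nu'_\xi(\zeta)>k$;
\item to each $x\in A$ with $\nu'_\xi(x)\le k$, one can assign a set $O(x)\in k\cS_\xi$ so that
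\begin{itemize}
\item $O(x)\sub[1,n_0(\xi,k)+\nu_\xi(x)]$;
\item $O(x)\mathbin{\triangle}O(y)\mathbin{\triangle}O(x+y)\sub[1,n_0(\xi,3k)]$ if all three are defined;
\item if $O(x)\sub[1,n]$, then $\nu_{\xi^\flat}(x)\le C^\flat(\xi,k,n)$.
\end{itemize}
\end{enumerate}
If the $n$-th map of every coloring of $\nu$ takes at most $\mu$ values, then the $n$-th map of every coloring of $\nu'$ takes at most $2^n\mu^{n+1}$ values.
\end{prop}
\begin{proof}
Let $\nu'_\xi(x)$ be the least $k\in\N$ for which there is a $(\xi,k)$-small set $F$ such that $\nu_\xi(\bar x+\Sigma F)\le k$ and, unless $k\ge K$, the parity of $|F|$ equals the $\zeta$-coordinate of $x$. Symmetric differences show that $\nu'_\xi$ is subadditive. Taking $F=\emptyset$ gives (T1), and Lemma~\ref{l:single} gives (T2).

Fix $\xi$ and $k$, and choose such a set $F(x)$ for each $x$ with $\nu'_\xi(x)\le k$. Let the $n$-th color of $x$ record:
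\begin{itemize}
\item the odd nodes of $F(x)$ of index at most $n$;
\item $\chi_n^{\xi,k}(\bar x+\Sigma F(x))$;
\item $\chi_n^{g_\xi(\rho),kD_\xi(\rho)}(\Sigma_\rho F(x))$ for all $\rho$ with $\|\rho\|\le n$.
\end{itemize}
All other elements get the same colors as $0$. This gives the stated bound on the number of colors.

To verify (S), let $(u_i)_{i\in s}$ be homogeneous, with $s\in\cS_\eta$ and $\xi,\eta<\theta$. Let $F$ be the symmetric difference of the $F(u_i)$. Then $\nu_\theta(\bar u_s+\Sigma F)\le C(\xi,\eta,\theta,k)$. For each $\rho$, the elements $\Sigma_\rho F(u_i)$ with $i\ge\|\rho\|$ form a homogeneous family, and there are fewer than $\|\rho\|$ others. So $\nu_{g_\theta(\rho)}(\Sigma_\rho F)$ is bounded by \eqref{eq:Dtheta}, hence by a constant multiple of $D_\theta(\rho)$. If $i<i'$ are consecutive elements of $s$, then $F(u_i)$ and $F(u_{i'})$ have the same odd nodes of index at most $i$. We may therefore remove those nodes from the chains for $F(u_{i'})$. The remaining chains cover the odd nodes of $F$, and their least indices form a member of $k\cS_\xi+\cS_\eta[k\cS_\xi]$. This family is contained in a multiple of $\cS_\theta$. Finally, the parity condition is inherited if $k<K$, and is void otherwise, provided that we take $C'(\xi,\eta,\theta,k)\ge k$. This proves (S).

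For (T3), write $\bar x=(\bar x+\Sigma F(x))+\Sigma_{\alpha+1}F(x)$ and use \eqref{eq:mono}. For (T4), suppose that $\nu'_\xi(\zeta)\le k$. As $k<K$, the root is odd for $F(\zeta)$. Lemma~\ref{l:key} gives $K<\nu_\xi(\Sigma F(\zeta))\le k$, which is absurd.

For (T5), let $O(x)$ be the set of indices of the odd nodes $v$ of $F(x)$ with $\rho(v)<\gamma(\xi)\le\rho(v^-)$. These nodes form an antichain, so $O(x)\in k\cS_\xi$. The first property follows from Lemma~\ref{l:key}, since $\nu_\xi(\Sigma F(x))\le\nu_\xi(x)+k$. For the second, apply the same lemma to $F=F(x)\mathbin{\triangle}F(y)\mathbin{\triangle}F(x+y)$, which is $(\xi,3k)$-small and satisfies $\nu_\xi(\Sigma F)\le3k$. Lastly, suppose that $O(x)\sub[1,n]$. Following odd children, we see that every odd node $v$ with $\rho(v^-)\ge\gamma(\xi)$ has index at most $n$. By (V2), $x$ is the sum of $x+\Sigma F(x)$, of $\Sigma_{\gamma(\xi)}F(x)$, and of at most $n$ elements with $\nu_0\le n$. Now \eqref{eq:mono} bounds $\nu_{\xi^\flat}(x)$.
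\end{proof}

Any scale on $A'$ with constants $C'$ that satisfies (T1)--(T5) will be called a \emph{twist} of $\nu$. It need not be the one constructed in the proof.

\begin{prop}\label{p:drift}
Let $\nu'$ be a twist of $\nu$, and let $(u_i)_{i\in J}$ be a family in $A$ that escapes in $\nu$ with modulus $\eps$.
\begin{enumerate}
\item The family escapes in $\nu'$ with modulus $\eps'$.
\item If it is $\chi^{\lambda,\kappa}$-homogeneous and $\nu_\lambda(u_i)\le\kappa$ for all $i$, then there is $s\sub J$ in $\cS_\Omega$ with $\nu'_0(u_s+\zeta)=1$.
\end{enumerate}
\end{prop}
\begin{proof}
(i) Suppose that $\nu'_\xi(u_s)\le k$ for all $s\sub J'$ in $\cS_{\eps'(\xi)}$. By (T5) and induction on $|s|$, the set $O(u_s)$ agrees above $n_0(\xi,3k)$ with the symmetric difference of the $O(u_i)$, $i\in s$. If the sets $O(u_i)$, $i\in J'$, lie in a common finite interval, then so do the $O(u_s)$. In that case $\nu_{\xi^\flat}(u_s)$ is bounded, contradicting escape in $\nu$.

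Otherwise, shrink $J'$ so that $b_i=\max O(u_i)\to\infty$ and the $O(u_i)$ converge pointwise to a finite set. Shrinking further, we may assume that $b_i>n_0(\xi,3k)$ and that $b_i\notin O(u_{i'})$ for $i'\ne i$. Then $\{b_i:i\in s\}\sub O(u_s)\in k\cS_\xi$ for all $s\sub J'$ in $\cS_{\eps'(\xi)}$. This contradicts Lemma~\ref{l:rank}.

(ii) We build a branch $t_0,t_1,\ldots$, starting at the root, together with successive subsets $s_0,s_1,\ldots$ of $J$. Suppose that $t_l$ has rank $\rho_l>0$. Put $\cB_0=\cS_\Omega$ and $\cB_l=\cS_{g(\rho_{l-1})}$ for $l>0$. Then $\cB_l$ contains all members of $\cS_{q(\rho_l)}+\cS_{g(\rho_l)}$ lying beyond some point. By escape, there is $s_l\sub J$ in $\cS_{q(\rho_l)}$, lying beyond that point and beyond the earlier sets, with
\[
\nu_{g_{\rho_l}(\rho_l)}(u_{s_l})\ge\sigma(\#t_l).
\]
Take $s_l$ minimal under inclusion. Let $t_{l+1}$ be a child of $t_l$ with $z(t_{l+1})=u_{s_l}$ and with index large enough for (V2). Minimality and the definition of $B$ give (V1).

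The ranks decrease, so we reach a leaf $t$. By downward induction, $s_l\cup s_{l+1}\cup\cdots\in\cB_l$. Since $\Sigma_{\rho_l}t$ is the sum of the $u_i$ over $s_{l+1}\cup s_{l+2}\cup\cdots\in\cS_{g(\rho_l)}$, property (S) gives (V3). So $t$ is valid, and by (T2), $s=\bigcup_ls_l$ is as required.
\end{proof}

\section{Heights}\label{sec:heights}

For integers $a\ge2$, put $r_a=100^{-a}$, $\delta_a=100^{-2a}$, and $L_a=1/\delta_a$. Let $X_a$ be the finite group with basis $\{\zeta_{a,m},e_{a,m}:1\le m\le L_a\}$, and let $Z_a$ be its subgroup generated by the $\zeta_{a,m}$. Put $X=\bigoplus_{a\ge2}X_a$. The subgroups $X_{<a}$, $X_{\ge a}$, and so on have the obvious meaning. Countable ordinals $\Omega_2<\Omega_3<\cdots$ will be fixed in Subsection~\ref{sec:towers}, by a recursion that involves ordinals only.

\begin{defn}
A \emph{height at $b$} is a function $H_b\colon X\to\delta_b\mathbb{Z}\cap[0,1]$ that vanishes at $0$ and depends only on the projection to $X_{\ge b}$, together with a coloring $\chi^b$ of $X$ each of whose maps determines $H_b$, such that:
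\begin{enumerate}[label=(H\arabic*)]
\item $H_b(x+y)\le\max(H_b(x),H_b(y))+\delta_b$;
\item $H_b(u_s)\le H_b(u_{\min s})+\delta_b$ whenever $(u_i)_{i\in s}$ is $\chi^b$-homogeneous and $\emptyset\ne s\in\cS_{\Omega_a}$ for some $a<b$.
\end{enumerate}
\end{defn}

We shall construct a height at $a$ from heights at all $b>a$. This recursion has no first step, and we solve it by compactness at the end of the section.

\subsection{Profiles}

A \emph{profile} is a finitely supported function $\{2,3,\ldots\}\to[0,\infty)$. Let $(\cP_r)_{r>0}$ be the smallest sets of profiles with the following properties:
\begin{itemize}
\item $\cP_r$ contains the profiles bounded by $r$ that are supported on at most one point;
\item if $h_1,\ldots,h_n\in\cP_{r/2}$ vanish below $n$, then $h_1\vee\dots\vee h_n\in\cP_r$.
\end{itemize}
Then $\cP_r=r\cP_1$, each $\cP_r$ is downward closed, and its members are bounded by $r$. Write $\delta_{[n,p]}$ for the restriction of $b\mapsto\delta_b$ to $[n,p]$. We have
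\begin{equation}\label{eq:profiles}
h,h'\in\cP_r\implies h\vee h'\in\cP_{2r}\text{ and }h+h'\in\cP_{4r};\qquad\delta_{[n,p]}\in\cP_{2\delta_n}.
\end{equation}
The last assertion follows by downward induction on $n$.

\subsection{The gauge}

Fix $a\ge2$ and heights $H_b$ for all $b>a$. For $b\le p$, put
\[
H_{b,p}(x)=\min\{H_b(x+y):y\in X_{<p}\}.
\]
This function satisfies (H1), is invariant under translation by $X_{<p}$, and is at most $H_{b,b}=H_b$. Define a coloring by
\[
\bar\chi^a_n(x)=\big(\chi^b_n(x+y):a<b\le n,\ y\in X_{<n}\big).
\]
Let $(u_i)_{i\in s}$ be $\bar\chi^a$-homogeneous with $s\in\cS_{\Omega_a}$. Applying (H2) to the families $(u_i+y)$, we get
\begin{equation}\label{eq:late}
H_{b,p}(u_s)\le H_{b,p}(u_{\min s})+\delta_b\qquad(a<b\le p\le\min s).
\end{equation}

In this subsection, intervals are finite and contained in $(a,\infty)$. For an interval $I$ with maximum $p$, let $\ell_I(x)$ be the least $l\in\N$ for which there are $h_1,\ldots,h_l\in\cP_{r_a}$ with
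\[
H_{b,p}(x)\le\max_ih_i(b)+l\delta_b\qquad\text{for all }b\in I.
\]
By (H1), $\ell_I$ is subadditive. We have $\ell_I(x)\le L_p$, and $\ell_I(x)=1$ if $x\in X_{<p}$. Put $\ell^a(x)=\sup_I\ell_I(x)$, so that $\ell^a\le L_n$ on $X_{\le n}$. In the situation of \eqref{eq:late}, if $\max I\le\min s$, then
\begin{equation}\label{eq:lateell}
\ell_I(u_s)\le\ell_I(u_{\min s})+1.
\end{equation}

Choose $d$ with $2^{-d}\le r_a$, and let $\cA=\cS_0[\cS_0[\cdots]]$, with $d$ copies of $\cS_0$. Let $f_0(n)\ge n$ bound the number of elements $\le n$ in a member of $\cA$. For $0<\theta<\Omega_a$, recursively choose $f_\theta\ge f_0$ dominating, up to a constant factor, each function $(n+1)f_\xi(n)$ with $\xi<\theta$.

A \emph{$(\xi,k)$-cut} for $x$ is a set $c\in k\cS_\xi$ such that $\ell_I(x)\le kf_\xi(\min I)$ for every interval $I$ disjoint from $c$. The \emph{gauge at $a$} is the family of functions
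\[
\nu^0_\xi(x)=\min\{k\in\N:x\text{ has a }(\xi,k)\text{-cut}\}\qquad(x\in X_{>a},\ \xi<\Omega_a).
\]
These functions are subadditive and are bounded by $L_n$ on $X_{\le n}$.

\begin{lemma}\label{l:gauge}
The gauge is a scale on $X_{>a}$, with constants that do not depend on the heights. The $n$-th map of each of its colorings takes at most $2^n$ times as many values as $\bar\chi^a_n$.
\end{lemma}
\begin{proof}
Choose a $(\xi,k)$-cut $c(x)$ whenever there is one, and let $c(x)=\emptyset$ otherwise. Let the $n$-th color of $x$ be $(\bar\chi^a_n(x),c(x)\cap[1,n])$. Consider a homogeneous family $(u_i)_{i\in s}$ as in (S). As $\cS_{\Omega_a}$ contains the singletons and eventually contains $\cS_\eta$, subadditivity allows us to assume that $s\in\cS_\eta\cap\cS_{\Omega_a}$.

Let $c=s\cup\bigcup_ic(u_i)$. For consecutive $i<i'$ in $s$, the sets $c(u_i)$ and $c(u_{i'})$ agree up to $i$. Hence $c$ belongs to $\cS_\eta+k\cS_\xi+\cS_\eta[k\cS_\xi]$, which is contained in a multiple of $\cS_\theta$. Let $I=[n,p]$ be disjoint from $c$. There are fewer than $n$ terms $u_i$ with $i<n$, and \eqref{eq:lateell} applies to the sum of all the others. So $\ell_I(u_s)\le(n+1)kf_\xi(n)$, which is at most a constant multiple of $f_\theta(n)$.
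\end{proof}

\begin{lemma}\label{l:bottom}
For every $0<\lambda<\Omega_a$, there is $\kappa\in\N$, not depending on the heights, with the following property. If $x\in X_{>a}$, $R\in\N$, $\ell^a(x)\le R$, and $(H_b(x))_{a<b\le R}\in\cP_1$, then $\nu^0_\lambda(x)\le\kappa$.
\end{lemma}
\begin{proof}
Unfold the definition of $\cP_1$ to depth $d$. This expresses $(H_b(x))_{a<b\le R}$ as the maximum of non-zero profiles $h_i$, each of which is in $\cP_{r_a}$ or is supported on one point, such that the minima of their supports form a member of $\cA$. Let $c$ consist of these minima and $R$. Choose $\kappa$ with $\cA+\cS_0\sub\kappa\cS_\lambda$.

Let $I$ be disjoint from $c$. If $I$ lies above $R$, then $\ell_I(x)\le R\le f_0(\min I)$. If $I$ lies below $R$, then at most $f_0(\min I)$ of the $h_i$ are non-zero on $I$, and they all belong to $\cP_{r_a}$. Again $\ell_I(x)\le f_0(\min I)$. So $c$ is a $(\lambda,\kappa)$-cut.
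\end{proof}

\begin{lemma}\label{l:escape}
If $(u_i)_{i\in J}$ is a $\bar\chi^a$-homogeneous family in $X_{>a}$ with $\ell^a(u_i)\to\infty$, then it escapes in the gauge with modulus $\xi\mapsto\xi+1$.
\end{lemma}
\begin{proof}
Suppose that $u_s$ has a $(\xi,k)$-cut $c(s)$ for every $s\sub J'$ in $\cS_{\xi+1}$. Shrinking $J'$, we may assume that all these $s$ are in $\cS_{\Omega_a}$ and that the sets $c(\{i\})$ converge pointwise to a finite set $c_\infty$.

We choose $i_1<i_2<\cdots$ in $J'$ and successive intervals $I_l=[n_l,p_l]$ above $c_\infty$. First take $n_l$ beyond the earlier intervals, and so large that the terms chosen earlier lie in $X_{<n_l}$. Then take $i_l$ beyond the earlier intervals, and so large that $c(\{i_l\})$ is disjoint from them and
\[
\ell^a(u_{i_l})>\max\big(L_{n_l},3kf_\xi(n_l)\big).
\]
At coordinates $b\le n_l$, the inequality defining $\ell_I$ holds automatically once $l\ge L_{n_l}$. So there is $p_l\ge n_l$ with $\ell_{I_l}(u_{i_l})>3kf_\xi(n_l)$.

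Let $s\sub\{i_1,i_2,\ldots\}$ be in $\cS_{\xi+1}$ and let $i_l\in s$. The terms before $i_l$ do not affect $\ell_{I_l}$. By \eqref{eq:lateell}, the sum of the terms after $i_l$ has $\ell_{I_l}\le kf_\xi(n_l)+1$. Hence $\ell_{I_l}(u_s)>kf_\xi(n_l)$, and $c(s)$ meets $I_l$. It follows that $\{p_l:i_l\in s\}\in k\cS_\xi$ for all such $s$, contradicting Lemma~\ref{l:rank}.
\end{proof}

\subsection{Towers}\label{sec:towers}

Write $L=L_a$. Let $A_0=X_{>a}$, and let $A_m$ be generated by $A_{m-1}$, $\zeta_{a,m}$, and $e_{a,m}$, so that $A_L=X_{\ge a}$. A \emph{tower at $a$} is a sequence $\nu^0,\ldots,\nu^L$ in which $\nu^0$ is the gauge and $\nu^m$ is a twist of $\nu^{m-1}$ on $A_m$. The $m$-th twist uses parameters $\lambda_{m-1},\eps_{m-1},\alpha_m,\Omega_a,\kappa_{m-1},K_m$, which we now choose in three stages, without reference to the heights.

\emph{Ordinals.} Take $\lambda_0>0$ greater than $\Omega_{a'}$ for all $a'<a$, and put $\lambda_m=\lambda_0+m$. Let $\eps_0(\xi)=\xi+1$, and let $\eps_m$ be the function $\eps'$ obtained from $\lambda_{m-1}$ and $\eps_{m-1}$. Put $\theta_L=\lambda_L$. For $m=L,\ldots,1$, put $\alpha_m=\gamma(\theta_m)$ and $\theta_{m-1}=\theta_m^\sharp$, where $\sharp$ refers to the $m$-th twist. Let $\Omega_a$ be a countable ordinal greater than all of these and closed under all the functions required by the $L$ twists.

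\emph{Radii.} Let $\kappa_0$ be given by Lemma~\ref{l:bottom} for $\lambda_0$. The constants $C_{m-1}$ of $\nu^{m-1}$, together with $\kappa_{m-1}$, determine the constants $C_m$ of $\nu^m$. Choose $\kappa_m$ at least as large as
\[
\hat C_{m-1}(\lambda_{m-1},\lambda_m,2\kappa_{m-1}),\quad\hat C_m(0,\lambda_m,1),\quad C_{m-1}(\lambda_{m-1},\Omega_{a'},\lambda_m,\kappa_{m-1})\ \ (a'<a).
\]

\emph{The numbers $K_m$.} Put $k_L=\kappa_L$. For $m=L,\ldots,1$, put $k_{m-1}=C^\sharp(\theta_m,k_m)$ and take $K_m>n_0(\theta_m,k_m)$, where $C^\sharp$ and $n_0$ refer to the $m$-th twist.

Given a tower, let
\[
U_m=\{x\in A_m:\nu^m_{\lambda_m}(x)\le\kappa_m\}.
\]
If $m$ is least such that the projection of $x$ to $X_{\ge a}$ lies in $U_m$, put $H_a(x)=m\delta_a$. If there is no such $m$, put $H_a(x)=1$. Let $\chi^a_n(x)$ record $H_a(x)$ and, when $m$ exists, the $n$-th color of the projection in the coloring of $\nu^m$ indexed by $(\lambda_m,\kappa_m)$.

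\begin{prop}\label{p:tower}
The function $H_a$, with this coloring, is a height at $a$. Moreover:
\begin{enumerate}
\item $H_a(e_{a,m})=m\delta_a$, and $H_a(z)=1$ for every non-zero $z\in Z_a$;
\item if $x\in X_{>a}$, $\ell^a(x)\le R$, and $(H_b(x))_{a<b\le R}\in\cP_1$, then $H_a(x)=0$;
\item for each $m<L$, there is a coloring refining $\bar\chi^a$ such that whenever $(u_i)_{i\in J}$ is an infinite homogeneous family in $X_{>a}$ with $H_a(u_i)\le m\delta_a$ and $\ell^a(u_i)\to\infty$, there is $s\sub J$ in $\cS_{\Omega_a}$ with
\[
H_a(u_s+\zeta_{a,m+1})\le(m+1)\delta_a.
\]
\end{enumerate}
\end{prop}
\begin{proof}
By (S), (T1), and the choice of $\kappa_m$, the set $U_m$ contains $U_{m-1}+U_{m-1}$. It also contains the sums of homogeneous families in $U_{m-1}$ indexed by members of $\cS_{\Omega_{a'}}$, $a'<a$. This gives (H1) and (H2).

(i) By (T1), $e_{a,m}\in U_m\setminus A_{m-1}$. Suppose that a non-zero $z\in Z_a$ lies in $U_L$. By (T3) and downward induction, its projection to $A_m$ satisfies $\nu^m_{\theta_m}\le k_m$ for every $m$. The first non-zero projection is some $\zeta_{a,m}$, and this contradicts (T4).

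(ii) This is Lemma~\ref{l:bottom}.

(iii) Combine $\bar\chi^a$ with the coloring of $\nu^m$ indexed by $(\lambda_m,\kappa_m)$. By Lemma~\ref{l:escape} and $m$ applications of Proposition~\ref{p:drift}(i), the family escapes in $\nu^m$ with modulus $\eps_m$. It lies in $U_m$, so Proposition~\ref{p:drift}(ii) gives $s$ with $\nu_0^{m+1}(u_s+\zeta_{a,m+1})=1$. Such an element belongs to $U_{m+1}$.
\end{proof}

\begin{prop}\label{p:limit}
There are heights $(H_a)_{a\ge2}$ such that each $H_a$ comes from a tower over the gauge determined by $(H_b)_{b>a}$.
\end{prop}
\begin{proof}
For $N\ge2$, start with $H_b=0$ and constant colorings for all $b>N$. Use Lemma~\ref{l:gauge} and Propositions \ref{p:twist} and \ref{p:tower} to construct towers and heights at $N,N-1,\ldots,2$. We take the limit of these systems along a non-principal ultrafilter.

For this, note that each object, evaluated at a given argument, ranges over a finite set that does not depend on $N$. This is clear for the heights. For the scales, it follows from the bound on the gauge and (T1). For the sets $O(x)$, it follows from (T5). For the colorings, fix $n$. The number of $n$-th colors at $a$ is bounded in terms of $a$, $n$, and the numbers of values of $\chi^b_n$ for $a<b\le n$. Downward induction on $a$ therefore gives bounds independent of $N$, and we identify colors with integers below these bounds.

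The constants and the coding trees do not depend on $N$. Each instance of subadditivity, of (S), of (T1)--(T5), and of the definition of $H_a$ and $\chi^a$ involves finitely many values. For (T2), this is because validity of a leaf does. The same is true of the definition of $\nu^0_\xi(x)$, since $\ell_I(x)=1$ as soon as $x\in X_{<\max I}$. Hence all these properties hold in the limit.
\end{proof}

\section{The group}\label{sec:group}

Fix heights as in Proposition~\ref{p:limit}. For $x\in X$ and $p\ge2$, let $h_p(x)$ be the profile $(H_{b,p}(x))_{2\le b\le p}$. For $j\ge2$, put
\[
V_j=\{x\in X_{\ge j}:h_p(x)\in\cP_{r_j}\text{ for all }p\}.
\]
As $H_b=H_{b,b}$, all heights are at most $r_j$ on $V_j$. Also, $\ell^a=1$ on $V_j$ for $a\le j$.

\begin{lemma}\label{l:topology}
If $x\in X_{\ge j}$ and the restriction of $h_p(x)$ to $[j,p]$ is in $\cP_{r_j}$ for all $p$, then $H_a(x)=0$ for $a<j$, and $x\in V_j$. Moreover, $V_{j+1}+V_{j+1}\sub V_j$.
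\end{lemma}
\begin{proof}
If $a<j$ and $H_b(x)=0$ for $a<b<j$, then $\ell^a(x)=1$. So $H_a(x)=0$ by Proposition~\ref{p:tower}(ii). Downward induction gives the first assertion. If $x,y\in V_{j+1}$, then on $[j,p]$, we have
\[
h_p(x+y)\le(h_p(x)\vee h_p(y))+\delta_{[j,p]}.
\]
By \eqref{eq:profiles}, the right-hand side is in $\cP_{8r_{j+1}}\sub\cP_{r_j}$.
\end{proof}

Thus the $V_j$ form a basis at $0$ for a metrizable group topology on $X$.

\begin{lemma}\label{l:notlc}
No $V_j$ is totally bounded.
\end{lemma}
\begin{proof}
For $a>j$, let $x_a=e_{a,m}$, where $m=r_j/\delta_a$. Then $H_a(x_a)=r_j$, and $H_b(x_a)=0$ for $b>a$. Proposition~\ref{p:tower}(ii), with $R=L_a$, shows by downward induction that $H_b(x_a)=0$ for $b<a$ too. So $x_a\in V_j$. If $a<a'$, then $H_{a'}(x_a+x_{a'})=r_j$, so $x_a+x_{a'}\notin V_{j+1}$.
\end{proof}

For $j\ge2$ and $a>j+1$, write $\zeta(a,j)=\zeta_{a,m+1}$, where $m=r_{j+1}/\delta_a$. These elements are pairwise distinct.

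\begin{prop}\label{p:subsum}
Every sequence in $V_{j+2}$ with no Cauchy subsequence has a subsum in $\zeta(a,j)+V_j$ for some $a>j+1$.
\end{prop}
\begin{proof}
Let $(x_n)$ be the sequence. Passing to a subsequence, we may assume that for some $j'$, we have $x_n+x_{n'}\notin V_{j'}$ whenever $n\ne n'$.

For each $i$, use the pigeonhole principle to find two terms $x_n,x_{n'}$, not used before, that have the same projection to $X_{\le i}$ and such that for each $b\le i$, the minima defining $H_{b,i}(x_n)$ and $H_{b,i}(x_{n'})$ are attained at the same $y$. Put $u_i=x_n+x_{n'}$. By (H1),
\[
H_b(u_i)\le\max\big(H_{b,i}(x_n),H_{b,i}(x_{n'})\big)+\delta_b\qquad(b\le i).
\]
By Lemma~\ref{l:topology}, $u_i\in V_{j+1}$ and $H_b(u_i)=0$ for $b\le j$. With \eqref{eq:profiles}, this gives
\begin{equation}\label{eq:u}
u_i\in(V_{j+1}\cap X_{>i})\setminus V_{j'}\quad\text{and}\quad(H_b(u_i))_{b\le i}\in\cP_{r_{j+1}}.
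\end{equation}
These properties persist if $u_i$ is replaced by a later term. So we may assume that for each $a$, the sequence $\ell^a(u_i)$ is either bounded or tends to infinity.

We claim that the second alternative occurs for some $a$. Suppose not, and let $R_a$ bound $\ell^a(u_i)$. By \eqref{eq:u} and Proposition~\ref{p:tower}(ii), $H_a(u_i)=0$ for $i\ge\max(a,R_a)$. Now take $a=j'+1$, and choose $n>\max(a,R_a)$ with $2R_a\delta_n\le r_a$. For large $i$, all the profiles $h_p(u_i)$ vanish below $n$. By the definition of $\ell^a$, each of them is bounded by $R_a\delta_{[n,p]}$ plus the maximum of $R_a$ members of $\cP_{r_a}$ that vanish below $n$. So $h_p(u_i)\in\cP_{8r_a}$. This puts $u_i$ in $V_{j'}$, a contradiction.

Let $a$ be least with $\ell^a(u_i)\to\infty$. As $u_i\in V_{j+1}$, we have $a>j+1$. Choose $R\in\N$ with
\[
R\ge L_a+2\ell^{a'}(u_i)+2\qquad\text{for all }a'<a\text{ and all }i.
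\]
Pass to a subsequence, reindexed by an infinite set $J\sub[R,\infty)$, that still satisfies \eqref{eq:u}, is homogeneous for the coloring of Proposition~\ref{p:tower}(iii) with $m=r_{j+1}/\delta_a$, and has $u_i\in X_{<i'}$ whenever $i<i'$ are in $J$. That proposition gives $s\sub J$ in $\cS_{\Omega_a}$ such that
\[
x=u_s+\zeta(a,j)\quad\text{satisfies}\quad H_a(x)\le r_{j+1}+\delta_a.
\]
The set $s$ is non-empty by Proposition~\ref{p:tower}(i). It remains to show that $x\in V_j$.

First consider the coordinates above $a$, which do not see $\zeta(a,j)$. Fix $p$. Let $i$ be the last element of $s$ below $p$ and $i'$ the first one that is at least $p$. If one of them does not exist, read the corresponding term as $0$. The terms before $u_i$ lie in $X_{<p}$, and \eqref{eq:late} applies to the terms from $u_{i'}$ on. Hence
\begin{equation}\label{eq:above}
H_{b,p}(x)\le\max\big(H_{b,p}(u_i),H_{b,p}(u_{i'})\big)+2\delta_b\qquad(a<b\le p).
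\end{equation}
For $a<b\le R$, \eqref{eq:late} gives $H_b(x)\le H_b(u_{\min s})+\delta_b$. Together with \eqref{eq:u}, the bound on $H_a(x)$, and \eqref{eq:profiles}, this shows that $(H_b(x))_{a\le b\le R}\in\cP_1$.

Next we show by downward induction that $H_{a'}(x)=0$ for $a'<a$. Assume that $H_b(x)=0$ for $a'<b<a$. Then $(H_b(x))_{a'<b\le R}\in\cP_1$. By \eqref{eq:above}, the bound $H_a(x)\le L_a\delta_a$, and the choice of $R$, we also have $\ell^{a'}(x)\le R$. Since $x\in X_{>a'}$, Proposition~\ref{p:tower}(ii) gives $H_{a'}(x)=0$.

Finally, let $h$ be the profile with value $r_{j+1}$ at $a$ and $0$ elsewhere. We have shown that
\[
h_p(x)\le\big(h_p(u_i)\vee h_p(u_{i'})\vee h\big)+2\delta_{[a,p]}.
\]
By \eqref{eq:profiles}, the right-hand side is in $\cP_{16r_{j+1}}\sub\cP_{r_j}$. As $x\in X_{\ge a}$, we conclude that $x\in V_j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:group}]
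Let $(c_j)_{j\ge2}$ list each element of $X$ infinitely often, with $c_j\in X_{<j}$. Let $Z=\bigoplus_aZ_a$. Define a homomorphism $c\colon Z\to X$ by sending $\zeta(a,j)$ to $c_j$ and the other $\zeta_{a,m}$ to $0$. Then $c(Z_a)\sub X_{<a}$. Put
\[
\Lambda=\{z+c(z):z\in Z\}.
\]
Suppose that $z\ne0$, and let $z_a\in Z_a$ be its last non-zero component. The projection of $z+c(z)$ to $X_{\ge a}$ is $z_a$, so $H_a(z+c(z))=1$ by Proposition~\ref{p:tower}(i). Thus $\Lambda\cap V_2=\{0\}$. So $\Lambda$ is discrete, and $X\to X/\Lambda$ is a local isomorphism.

Let $G$ be the completion of $X/\Lambda$. It is a Polish group of exponent $2$, and by Lemma~\ref{l:notlc}, it is not locally compact. Write $\pi\colon X\to G$ for the natural map and $W_j$ for the closure of $\pi(V_j)$. The $W_j$ form a basis of neighborhoods of $0$, and $W_{j+1}+W_{j+1}\sub W_j$.

Let $O\sub G$ be open and non-empty. Choose $j\ge3$ with $\pi(c_j)+W_{j-1}\sub O$. Let $(g_n)$ be a sequence in $W_{j+2}$ with no convergent subsequence, and choose $x_n\in V_{j+2}$ with $g_n+\pi(x_n)\in W_{j+n}$. Then $(x_n)$ has no Cauchy subsequence. By Proposition~\ref{p:subsum}, $x_s\in\zeta(a,j)+V_j$ for some finite set $s$ and some $a$. Now $\pi(\zeta(a,j))=\pi(c_j)$ and $g_s+\pi(x_s)\in W_j$. Therefore
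\[
g_s\in\pi(c_j)+W_j+W_j\sub O,
\]
and $G$ has the subsum property.
\end{proof}

\end{document}
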